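\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\LL{\mathcal{L}}
\newcommand\one{\mathbf{1}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\renewcommand\d{\,\mathrm{d}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}

\title{Linnik's theorem with exponent $13/2$ without $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a sieve that passes from products of three primes to primes, with a loss that is quadratic rather than linear in the distance from the level of distribution to $1$. Combining it with Burgess' bound, we prove without using zeros of $L$-functions that every reduced residue class to a large modulus $q$ contains a prime $p\le q^{13/2}$. The previous exponents for proofs of this kind were $350$, due to Matom\"aki, Merikoski and Ter\"av\"ainen, and $138$, due to Granville.
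\end{abstract}

\maketitle

\section{Introduction}

This paper gives a sieve proof of Linnik's theorem with a one-digit exponent. We describe this application first and the sieve afterwards.

\subsection{Linnik's theorem}
Linnik \cite{Linnik} showed that the least prime in any reduced class modulo $q$ is $\ll q^L$ for an absolute constant $L$. A close study of the zeros of Dirichlet $L$-functions gave $L=5.5$ (Heath-Brown \cite{HB}) and then $L=5$ (Xylouris \cite{Xy}). The zero-free half-plane in the recent preprint \cite{OpenAI}, together with the zero density estimate of \cite{CGL}, gives every $L>7/3$.

A separate line of work asks what can be proved without the zeros. Friedlander and Iwaniec (\cite[Chapter 24]{Opera}, \cite{FI}) found a sieve proof that needs only the classical zero-free region, with $L=75\,744\,000$. Granville, Harper and Soundararajan \cite{GHS} gave a pretentious proof with no explicit exponent. Matom\"aki, Merikoski and Ter\"av\"ainen \cite[Theorem 1.1]{MMT} obtained $L=350$ by a sieve argument in which no zeros appear. Most recently, Granville \cite[Theorem 4]{Granville} reached $L=138$. He combined their sieve with an argument of Pollack and with the elementary inequality behind OpenAI's exclusion of Siegel zeros. We prove the following, again without any use of zeros.

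\begin{theorem}\label{thm:Linnik}
There are effectively computable constants $q_0$ and $c>0$ such that, for all $q\ge q_0$ and $a\in\Z_q^\times$,
\[
\sum_{\substack{q^{35/6}<p\le q^{13/2}\\ p\equiv a\Mod q}}\frac1p\ge\frac{c}{\varphi(q)}.
\]
In particular, some prime $p\le q^{13/2}$ satisfies $p\equiv a\Mod q$.
\end{theorem}

Besides Mertens' estimates and the Brun--Titchmarsh inequality, we quote only Burgess' bound and the elementary inequality just mentioned; see Section~\ref{sec:prelim}. No Dirichlet series is continued analytically. We do not reach the exponents that are known through the zeros, and our argument stops short of Xylouris' value $5$.

\subsection{The sieve theorem}
We measure the size of an integer by
\[
v(n)=\frac{\log n}{\LL},\qquad \LL=\frac13\log q.
\]
For a bounded function $g$ on $[0,1]$ and a squarefree integer $n>1$, put
\[
\Theta_g(n)=\sum_{d\mid n}\mu(d)\int_{\log d/\log n}^1g(t)\d t,\qquad
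\|g\|^2=\int_0^1g^2,\qquad \Var g=\|g\|^2-\Big(\int_0^1g\Big)^2 .
\]

\begin{definition}[Matched pair]
Let $u>1$, and let $(g_j)_{j\in\Z}$ and $(h_j)_{j\in\Z}$ be real sequences with
\[
g_{-j}=g_j,\qquad h_{-j}=-h_j,\qquad |g_{j+1}-g_j|=|h_{j+1}-h_j|.
\]
Set $g(t)=g_j$ and $h(t)=h_j$, where $j$ is the integer nearest to $u(t-1/2)$. We call $(g,h)$ a \emph{matched pair of length $u$}.
\end{definition}

\begin{theorem}\label{thm:sieve}
Fix a matched pair $(g,h)$ of length $u$, a constant $C\ge1$ and a smooth compactly supported function $f\ge0$. Let $A\colon\Z_q^\times\to\R_{\ge0}$ have mean $\overline A$, and put $A(n)=0$ when $(n,q)>1$. Assume one of the following.
\begin{itemize}
\item[(A1)] (One class) $A(n)=\varphi(q)\one_{n\equiv a\Mod q}$, $u\ge15$, and $\operatorname{supp}f\subset(u,\infty)$.
\item[(A2)] (Few characters) $A=\sum_\chi c_\chi\chi$ with $\sum_\chi|c_\chi|\le C$, and $\operatorname{supp}f\subset(u,\infty)$.
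\item[(A3)] (Bounded order) $A=\sum_\chi c_\chi\chi$ with $\sum_\chi|c_\chi|\le C$, only characters of order at most $C$ occur, and $\operatorname{supp}f\subset(3u/4,\infty)$.
\end{itemize}
Then, as $q\to\infty$,
\begin{multline*}
(\Var g-\|h\|^2)\sum_p\frac{A(p)f(v(p))}{p}\\
\ge\sum_{\substack{n=p_1p_2p_3\\ \mu(n)\ne0}}\frac{A(n)\Theta_g(n)^2f(v(n))}{n}-2\|h\|^2\,\overline A\int f(v)\frac{\d v}{v}+o(1).
\end{multline*}
Here each $n$ is counted once.
\end{theorem}

\begin{remark}
The two functions have jumps of equal size, but the signs of the jumps are free. If those of $h$ alternate while those of $g$ accumulate, then $\|h\|$ is small and the theorem bounds the primes from below. With the roles reversed it bounds them from above. We use both directions.
\end{remark}

\section{Discussion of the proofs}

\subsection{Proof of Theorem~\ref{thm:sieve}}
The squares $\Theta_g(n)^2$ and $\Theta_h(n)^2$ look like Selberg weights, except that they involve all pairs $d,d'$ of divisors of $n$. Passing to complementary divisors, we may assume that $dd'<n$. The matching condition makes the pairs with $n^{1-1/u}<dd'<n$ cancel, up to a term supported on the primes. What remains is a type I sum.

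In every case we evaluate this sum to level about $n/q^{1/3}$, instead of the level $n/q$ used in \cite{MMT}. The possibility of gaining from Burgess' bound is noted in \cite{MMT}. It is combined with a sieve in the work of Szab\'o \cite{Szabo} and of Matom\"aki and Ter\"av\"ainen \cite{MT1} on products of primes.

\subsection{Proof of Theorem~\ref{thm:Linnik}}
The plan is that of \cite{MMT}, and has its roots in Bombieri's asymptotic sieve and in \cite[Chapter 24]{Opera}. A class with few primes contains few products of three primes, whereas Fourier analysis on $\Z_q^\times$ shows that it contains many.

At level of distribution $1-1/u$, the linear sieve loses about $4/u$ in the first step. Theorem~\ref{thm:sieve} loses about $2\pi^2/u^2$. In the second step only boundedly many characters matter. For these, (A2) gives a Brun--Titchmarsh constant below $3$ as soon as the primes exceed $q^{1+\eps}$. Quadratic characters need a separate argument. We show that they cannot be too biased on the primes between $y$ and $yq^{2/3}$, and we let the largest of the three primes run over such a range.

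\section{Notation and preliminaries}\label{sec:prelim}

Characters are taken modulo $q$, and $\chi_0$ is the principal one. We write $y_+=\max\{y,0\}$, and $o(1)$ refers to $q\to\infty$. All estimates are effective.

For a fixed compact interval $I\subset(3,\infty)$, Mertens' estimate gives
\[
\sum_{v(p)\in I}\frac{v(p)}{p}=|I|+o(1).
\]
We write $\E_I$ for the average over these primes with weights proportional to $v(p)/p$, and we put $F_I(\chi)=\E_I\chi(p)$. By orthogonality and the Brun--Titchmarsh inequality,
\begin{equation}\label{eq:L2}
\sum_\chi|F_I(\chi)|^2\ll_I1.
\end{equation}

\begin{lemma}[Burgess' bound]\label{le:Burgess}
For every $\eps>0$ there is $\eta>0$ such that $\sum_{n\le N}\chi(n)\ll_\eps N^{1-\eta}$ whenever $\chi\neq\chi_0$ and $N\ge q^{1/3+\eps}$. For characters of order at most $C$ this holds for $N\ge q^{1/4+\eps}$, with an implied constant that also depends on $C$.
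\end{lemma}

\begin{proof}
See \cite{Burgess} and \cite[Lemma 2.4]{HB}. This form is stated in \cite[Section 3]{MT2}.
\end{proof}

\begin{lemma}\label{le:inert}
For every fundamental discriminant $d\ne1$ and every integer $x\ge3$,
\[
\sum_{\substack{p\le x\\ (d/p)=-1}}\frac{\log p}{p}\le\frac12\log x+\frac14\log|d|+\log\log x+O(1).
\]
\end{lemma}

\begin{proof}
This is \cite[Theorem 6]{Granville}. Its proof, which develops an argument of OpenAI, estimates a determinant and involves no $L$-functions.
\end{proof}

\section{The sieve}

\begin{lemma}\label{le:identity}
Let $0<\delta<1$. Let $g,h\colon\R\to\R$ be smooth, with $g(1-t)=g(t)$, $h(1-t)=-h(t)$ and
\begin{equation}\label{eq:match}
|g(s)-g(t)|=|h(s)-h(t)|\qquad\text{whenever }|s-t|\le\delta.
\end{equation}
Then there is a smooth function $H$ on $\R^2$, vanishing for $s+t\ge1-\delta$, such that every squarefree $n>1$ satisfies
\begin{equation}\label{eq:identity}
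\Theta_g(n)^2+\Theta_h(n)^2-(\|g\|^2-\|h\|^2)\one_{n\text{ prime}}
=\sum_{d,d'\mid n}\mu(d)\mu(d')H\Big(\frac{\log d}{\log n},\frac{\log d'}{\log n}\Big).
\end{equation}
Moreover $\int_0^1\partial_1\partial_2H(t,t)\d t=2\|h\|^2$.
\end{lemma}

\begin{proof}
Put $M(t)=\sum_{d\mid n,\,d\le n^t}\mu(d)$, so that $\Theta_g(n)=\int_0^1gM$. Let
\[
B(s,t)=\tfrac12(h(s)+h(t))^2-\tfrac12(g(s)-g(t))^2=g(s)g(t)+h(s)h(t)-k(s)-k(t),
\]
where $k=(g^2-h^2)/2$. We have $\int_0^1M=\Lambda(n)/\log n=\one_{n\text{ prime}}$, and $M=1$ on $[0,1)$ if $n$ is prime. So the left-hand side of \eqref{eq:identity} equals
\[
\int_0^1\!\!\int_0^1B(s,t)M(s)M(t)\d s\d t.
\]
Replacing $d$ by $n/d$ shows that $M(1-t)=-\mu(n)M(t)$ for almost all $t$. Also $B(1-s,1-t)=B(s,t)$. The integral is therefore twice its part over $s+t<1$. This gives \eqref{eq:identity} with
\[
H(s,t)=2\int_s^\infty\!\!\int_t^\infty B(s',t')\one_{s'+t'<1}\d t'\d s'.
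\]
By \eqref{eq:match}, applied to $s$ and $1-t$, the function $B$ vanishes on the strip $|s+t-1|\le\delta$. Hence $H$ is smooth and vanishes where claimed. Finally, $\partial_1\partial_2H(t,t)=4h(t)^2\one_{t<1/2}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:sieve}}

Convolve $g$ and $h$ with an even smooth probability density supported in $(-\eps,\eps)$. The jumps are $1/u$ apart, so the new functions satisfy \eqref{eq:match} with $\delta=1/u-2\eps$. The norms change by $O(\eps)$, and so does $\Theta_g(n)$ when $n$ has at most three prime factors. We first prove the inequality for the smoothed functions. We take $\eps$ so small that $\operatorname{supp}f\subset(1/\delta,\infty)$, or $\operatorname{supp}f\subset(3/(4\delta),\infty)$ in case (A3).

Let $W(n)$ be the right-hand side of \eqref{eq:identity}, and let
\[
S(\chi)=\sum_n\frac{\mu^2(n)W(n)\chi(n)f(v(n))}{n}.
\]
We shall show that
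\begin{equation}\label{eq:mean}
\sum_n\frac{\mu^2(n)W(n)A(n)f(v(n))}{n}=2\|h\|^2\,\overline A\int f(v)\frac{\d v}{v}+o(1).
\end{equation}
The inequality then follows from \eqref{eq:identity}: discard $\Theta_h^2$, and keep $\Theta_g^2$ only on products of three primes and on primes, where it equals $(\int_0^1g)^2$.

Write $d=n_2n_3$, $d'=n_2n_4$ and $n=n_1n_2n_3n_4$, with $n_2=(d,d')$. Then
\begin{equation}\label{eq:four}
S(\chi)=\sum_{n_1,\dots,n_4}\frac{\mu^2(n)\mu(n_3)\mu(n_4)\chi(n)}{n}\,\Phi(v(n_1),\dots,v(n_4)),
\end{equation}
where
\[
\Phi(x)=G(x_1+\dots+x_4,\ x_2+x_3,\ x_2+x_4),\qquad G(v,s,t)=f(v)H(s/v,t/v).
\]
In a nonzero term we have $v(n_1)\ge\delta v(n)$. Hence, for some fixed $\eps'>0$,
\begin{equation}\label{eq:long}
n_1\ge q^{1/3+2\eps'}\ \text{ in cases (A1) and (A2)},\qquad n_1\ge q^{1/4+2\eps'}\ \text{ in case (A3)}.
\end{equation}
On $[0,\infty)^4$ the function $\Phi$ agrees with a smooth compactly supported function. So there we may write
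\begin{equation}\label{eq:Fourier}
\Phi(x)=\int_{\R^4}\widehat\Phi(\xi)e^{-z_1x_1-\dots-z_4x_4}\d\xi,\qquad z_j=1+i\xi_j,
\end{equation}
with $\widehat\Phi$ rapidly decreasing.

\subsection*{The principal character}
We follow the method of \cite[Lemma 4.1]{Polymath}. By \eqref{eq:four} and \eqref{eq:Fourier},
\[
S(\chi_0)=\int_{\R^4}\widehat\Phi(\xi)\prod_{p\nmid q}\Big(1+\frac{p^{-z_1/\LL}+p^{-z_2/\LL}-p^{-z_3/\LL}-p^{-z_4/\LL}}{p}\Big)\d\xi.
\]
The product is always $O(\LL^4)$. For $|\xi|\le\LL^{1/2}$ it is $(1+o(1))z_3z_4/(z_1z_2)$. This follows from the estimate $\prod_p(1-p^{-1-s})^{-1}=1/s+O(1)$, valid for $\Re s>0$ and $|s|\le1$, because each factor equals $1$ at $z=0$ and $\sum_{p\mid q}(\log p)/p\ll\log\log q$. Thus
\[
S(\chi_0)=\int_0^\infty\!\!\int_0^\infty\partial_3\partial_4\Phi(x_1,x_2,0,0)\d x_1\d x_2+o(1).
\]
The terms in which $G$ is differentiated in its first variable integrate to zero over $x_1$. What remains is
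\[
\int f(v)\frac{\d v}{v}\int_0^1\partial_1\partial_2H(t,t)\d t=2\|h\|^2\int f(v)\frac{\d v}{v}.
\]

\subsection*{The other characters}
On $\mathbb N^4$, the function $\mu^2(n)\mu(n_3)\mu(n_4)$ is the Dirichlet convolution of $\mu(m_3)\mu(m_4)$ with the multiplicative function $\gamma(r_1,\dots,r_4)$ whose local generating series is
\[
(1+X_1+X_2-X_3-X_4)\frac{(1-X_1)(1-X_2)}{(1-X_3)(1-X_4)}.
\]
This series has bounded coefficients and no linear terms. So $r=r_1r_2r_3r_4$ is squarefull on the support of $\gamma$, and $\gamma\ll q^{o(1)}$ in our range. Substitute $n_j=r_jm_j$ in \eqref{eq:four}.

The terms with $r>q^{\eps'}$ contribute $O(q^{-\eps'/2+o(1)})$ to each $S(\chi)$. They are also negligible in \eqref{eq:mean} in case (A1). Indeed, for $y\ge q^5$ those with $n\in(y,2y]$ contribute
\[
\ll\frac{q^{1+o(1)}}{y}\sum_{\substack{q^{\eps'}<r\le2y\\ r\text{ squarefull}}}\Big(\frac{y}{qr}+1\Big)\ll q^{o(1)}\big(q^{-\eps'/2}+qy^{-1/2}\big).
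\]
For $r\le q^{\eps'}$, \eqref{eq:long} lets us apply Lemma~\ref{le:Burgess} and partial summation to the sum over $m_1$. This saves a power of $q$ for each $\chi\ne\chi_0$ occurring in $A$, and proves \eqref{eq:mean} in cases (A2) and (A3).

In case (A1) we must also sum over $\chi$. Apply Vaughan's identity
\[
\mu=2\mu_{\le q}-\mu_{\le q}*\mu_{\le q}*1+\mu_{>q}*\mu_{>q}*1
\]
to $\mu(m_3)$ and $\mu(m_4)$. Split all variables dyadically, discard the boxes on which $\Phi$ vanishes, and separate the variables by \eqref{eq:Fourier}. It remains to save a power of $q$ in sums
\begin{equation}\label{eq:prod}
\sum_{\chi\ne\chi_0}\overline\chi(a)\prod_jD_j(\chi),\qquad D_j(\chi)=\sum_{N_j/2<m\le N_j}\frac{\alpha_j(m)\chi(m)}{m},
\end{equation}
with boundedly many factors, $\alpha_j\ll q^{o(1)}$ and (if $\eps'$ is small) $\prod_jN_j\ge q^5$. Powers of $1+|\xi|$ are harmless, and we omit them.

Call $D_j$ \emph{smooth} if $\alpha_j(m)=m^{-z_i/\LL}$ for some $i$. The factor $D_1$ is smooth, with $N_1\ge q^{1/3+\eps'}$. Either two of the other factors have length at least $q$, or every factor is smooth or has length at most $q$.

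Suppose that some smooth factor has $N_j\ge q^{1.1}$. The sum of $\alpha_j(m)/m$ over a residue class is independent of the class up to $O(1/N_j)$. By orthogonality, \eqref{eq:prod} is then $\ll q^{1+o(1)}/N_j$.

Otherwise, the factors other than $D_1$ can be divided into two groups, each of length at least $q$. This is clear in the first alternative above. In the second, these factors have lengths at most $q^{1.1}$ and total length at least $q^{3.9}$, so we can choose a group with length in $[q,q^{2.1}]$. By orthogonality, the product $D$ of either group satisfies $\sum_\chi|D(\chi)|^2\ll q^{o(1)}$. The Cauchy--Schwarz inequality bounds \eqref{eq:prod} by $q^{o(1)}\max_{\chi\ne\chi_0}|D_1(\chi)|$, and Lemma~\ref{le:Burgess} completes the proof of \eqref{eq:mean}.

\subsection*{Removing the smoothing}
By the Brun--Titchmarsh inequality in case (A1), and trivially otherwise, $\sum_pA(p)f(v(p))/p\ll1$. If $n=p_1p_2p_3$ has least prime factor $n^t$, then $\Theta_g(n)\ll t$ both before and after smoothing. Hence smoothing changes $\Theta_g(n)^2$ by $O(\eps t)$. The sum of $tA(n)f(v(n))/n$ over such $n$ is $O(1)$, as one sees by summing first over the largest prime factor in the same way and then using Mertens' estimates. Letting $\eps\to0$ finishes the proof. \qed

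\section{Fourier coefficients of the primes}

For $v\ge3$ define
\[
\kappa(v)=2+\frac{18(v-1)}{25v^2-66v+9}.
\]
The zeros of the denominator are $0.14\ldots$ and $2.49\ldots$, and both residues are positive. So $\kappa-2$ is decreasing and log-convex. We have $\kappa(3)=3$, $\kappa(4)<2.38$ and $\kappa(5)<2.24$; the linear sieve would give $2v/(v-1)$ in place of $\kappa(v)$ below.

Call $(K,K')$ \emph{admissible} for a compact interval $I\subset(3,\infty)$ if
\[
K\ge\frac1{|I|}\int_I\kappa(v)\d v,\qquad K'\ge\frac1{|I|}\int_I\kappa(4v/3)\d v,\qquad 2.11\le K'\le2.4.
\]
In this section $I$ and an admissible pair are fixed, and $F=F_I$.

\begin{lemma}[Brun--Titchmarsh estimate]\label{le:BT}
Let $A(n)=\Psi(\chi_1(n),\dots,\chi_k(n))$, where $\Psi\ge0$, and where $k$, $\sup\Psi$ and the Lipschitz constant of $\Psi$ are bounded. Then $\E_IA(p)\le K\overline A+o(1)$. If the $\chi_j$ have bounded order, then $K$ may be replaced by $K'$.
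\end{lemma}

\begin{proof}
By taking Fej\'er means we may assume that $\Psi$ is a nonnegative trigonometric polynomial of bounded degree. For $u>3$, use the matched pair of length $u$ with
\[
g_0=h_0=0,\qquad g_1=h_1=1,\qquad g_j=\tfrac13,\quad h_j=\tfrac53\quad(j\ge2).
\]
Here
\[
\|h\|^2=\frac{25u-57}{9u},\qquad \|h\|^2-\Var g=\frac{25u^2-66u+9}{9u^2}.
\]
Dropping the products of three primes in Theorem~\ref{thm:sieve} gives
\[
\sum_p\frac{A(p)f(v(p))}p\le\kappa(u)\overline A\int f(v)\frac{\d v}v+o(1).
\]
Now majorize $v\one_I(v)$ by a sum of smooth functions with short supports. To a piece supported near $v$, apply this with $u$ slightly below $v$, or slightly below $4v/3$ for characters of bounded order.
\end{proof}

\begin{lemma}\label{le:coeff}
The following inequalities hold up to $o(1)$, for non-principal characters.
\begin{itemize}
\item[(i)] $\sum_{\chi\in\mathcal X}|F(\chi)|^2\le K-1$ for every set $\mathcal X$ of bounded size.
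\item[(ii)] $|F(\chi)|+|F(\chi')|\le K/2$ if $\chi'\notin\{\chi,\overline\chi\}$.
\item[(iii)] $|F(\chi)|\le0.25+0.204K$ if $\chi$ has order $m\ge30$.
\item[(iv)] $|F(\chi)|\le0.327K'$ if $\chi$ has order $m$ with $3\le m<30$ and $m\ne4$.
\item[(v)] $\max\{|\Re F(\chi)|,|\Im F(\chi)|\}\le K'/4$ if $\chi$ has order $4$.
\end{itemize}
\end{lemma}

\begin{proof}
We omit the terms $o(1)$.

(i) Put $P=\chi_0+\sum_{\mathcal X}\overline{F(\chi)}\chi$ and $V=1+\sum_{\mathcal X}|F(\chi)|^2$. By Lemma~\ref{le:BT}, $V^2=|\E_IP|^2\le\E_I|P|^2\le KV$.

(ii) The left-hand side is $\E_IP$ with $P=\Re(\alpha\chi+\alpha'\chi')$ and $|\alpha|=|\alpha'|=1$, where the coefficient of a real character is real. Since $P$ has mean zero on $\Z_q^\times$, applying Lemma~\ref{le:BT} to $P_+$ reduces us to showing that $|P|$ has mean at most $1$. If neither character is real, then $P^2$ has mean $1$. If $\chi$ is real, then $|P|=1+\alpha\chi\Re(\alpha'\chi')$, which has mean $1$.

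(iii), (iv) The argument is a dual form of \cite[Lemma 5.1]{MMT}. Choose $|\alpha|=1$ with $\alpha F(\chi)=|F(\chi)|$, and apply Lemma~\ref{le:BT} to $(\Re(\alpha\chi)-\tau)_+$. This function is positive on a set of consecutive $m$th roots of unity, so
\[
|F(\chi)|\le\tau+K\,E_m(\tau),\qquad E_m(\tau)=\max_{0\le k\le m}\Big(\frac{\sin(\pi k/m)}{m\sin(\pi/m)}-\frac{\tau k}m\Big).
\]
For $m<30$ we may replace $K$ by $K'$. For $m\ge30$,
\[
E_m(1/4)\le\max_{0\le y\le1}\Big(\frac{1.002\sin\pi y}{\pi}-\frac y4\Big)<0.204.
\]
For $m=5$ and $m\ge7$ we have $E_m(0)\le1/(8\sin(\pi/8))<0.327$. For $m=6$ we have $E_6(1/4)=5/24$, and $1/4+5K'/24\le0.327K'$ since $K'\ge2.11$.

For $m=3$, the three values of $\chi(p)$ have probabilities $\pi_j\le K'/3$. Hence
\[
|F(\chi)|^2=\tfrac12\Big(3\sum_j\pi_j^2-1\Big)\le1-K'+K'^2/3\le(0.327K')^2.
\]

(v) Each of the four values of $\chi(p)$ has probability at most $K'/4$.
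\end{proof}

\section{A triple convolution estimate}

Given pairs $(K_j,K_j')$ for $j=1,2,3$, define
\begin{gather*}
R=\frac{K_1}2\sqrt{(K_2-1)(K_3-1)},\\
\beta=\max\Big\{0.68,\ \ 2\prod_{j=1}^3(0.25+0.204K_j),\ \ 0.07K_1'K_2'K_3'\Big\},
\end{gather*}
and
\begin{equation}\label{eq:T}
T=1-\max_{1/2\le s\le1}\Big((1-s)R+\Big(2-\frac1s\Big)\beta\Big)\ge1-\beta-\big(\sqrt R-\sqrt\beta\big)^2.
\end{equation}

\begin{proposition}\label{prop:triple}
Let $I_1,I_2,I_3\subset(3,\infty)$ be fixed compact intervals, and let $(K_j,K_j')$ be admissible for $I_j$. Assume that $|F_{I_1}(\psi)|\le0.68$ for every quadratic character $\psi$. Then, for every $a\in\Z_q^\times$,
\[
\varphi(q)\,\E_{I_1}\E_{I_2}\E_{I_3}\one_{p_1p_2p_3\equiv a\Mod q}\ge T+o(1).
\]
\end{proposition}

\begin{proof}
Write $F_j=F_{I_j}$. The left-hand side equals
\[
1+\sum_{\chi\ne\chi_0}\overline\chi(a)F_1(\chi)F_2(\chi)F_3(\chi).
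\]
Fix $\eps>0$. By \eqref{eq:L2}, the characters with $|F_1(\chi)|\le\eps$ contribute $O(\eps)$, and the remaining ones form a set $\mathcal X$ of bounded size. It suffices to bound the contribution of $\mathcal X$ in absolute value by $1-T+o(1)$. We may assume that $\mathcal X$ is nonempty, and we again omit the terms $o(1)$.

Choose $\chi\in\mathcal X$ with $x=|F_1(\chi)|$ maximal, and put
\[
\mathcal O=\{\chi,\overline\chi\},\qquad M=\sum_{\chi'\in\mathcal O}|F_2(\chi')F_3(\chi')|,\qquad Q=\sqrt{(K_2-1)(K_3-1)}.
\]
The contribution of $\mathcal O$ is at most $xM$. We claim that it is also at most $\beta$. For quadratic $\chi$ this follows from the hypothesis. For orders other than $2$ and $4$ it follows from Lemma~\ref{le:coeff}(iii) and (iv), as $2\cdot0.327^3<0.07$. For order $4$ write
\[
F_j(\chi)=s_j\frac{1+i}2+s_j'\frac{1-i}2,\qquad s_j,s_j'\in\R.
\]
Lemma~\ref{le:coeff}(v) says that $|s_j|+|s_j'|\le K_j'/2$. Any product of $\overline\chi(a)$ and three numbers $(1\pm i)/2$ has real part $\pm1/4$. So $\mathcal O$ contributes at most $K_1'K_2'K_3'/16\le\beta$, which proves the claim.

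By Lemma~\ref{le:coeff}(i) and (ii), the contribution of $\mathcal X$ is now at most
\[
\min\{xM,\beta\}+\min\{x,K_1/2-x\}(Q-M).
\]
If $x\le K_1/4$, this is at most $xQ\le R/2$, the value at $s=1/2$ in \eqref{eq:T}. Otherwise $x=sK_1/2$ with $1/2<s\le1$. As a function of $M$, the expression is then largest at $M=\beta/x$, where it equals $(1-s)R+(2-1/s)\beta$.
\end{proof}

\section{Linnik's problem}

The next proposition supplies the hypothesis on quadratic characters.

\begin{proposition}\label{prop:quadratic}
Let $35/6\le w\le12$ be fixed and let $q$ be large. Then $|F_{[w,w+2]}(\psi)|\le0.6795$ for every quadratic character $\psi$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:Linnik} assuming Proposition~\ref{prop:quadratic}}
Let $A(n)=\varphi(q)\one_{n\equiv a\Mod q}$ and
\[
P=\sum_{17.5<v(p)\le19.5}\frac{A(p)}{p}.
\]
We must show that $P\gg1$. For $n=p_1p_2p_3$ put $t_j=\log p_j/\log n$ and
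\[
\sigma(t)=\Big(4\prod_{j=1}^3\sin\pi t_j-0.055\Big)_+,\qquad \Omega(t)=\frac{\sigma(t)^2}{t_1t_2t_3}.
\]

\subsubsection*{The upper bound}
For $u\in[17.5,19.5]$ let $\xi=2\pi/u$, and take
\[
g_j=\cos(\xi j),\qquad h_j=(-1)^j\tan(\xi/2)\sin(\xi j).
\]
These form a matched pair of length $u$, since both jumps from $j$ to $j+1$ have size $2\sin(\xi/2)|\sin(\xi(j+1/2))|$.

Let $s_\xi$ be the piecewise linear function that agrees with $\sin(\xi y)$ on $\Z+1/2$. With $\langle y\rangle$ the nearest integer to $y$, we have
\begin{equation}\label{eq:interp}
\int_0^x\cos(\xi\langle y\rangle)\d y=\frac{s_\xi(x)}{2\sin(\xi/2)},\qquad
|s_\xi(x)-\sin\xi x|\le\frac{\xi^2}8\max_{|y-x|\le1}|\sin\xi y|.
\end{equation}
Using this with $2\xi$ in place of $\xi$ and with $x=u/2$, we get
\[
2\|h\|^2\le\Big(1+\frac{\xi^3}{u\sin\xi}\Big)\tan^2\frac\pi u\le1.0076\tan^2\frac\pi u.
\]
Pairing complementary divisors of a squarefree $n=p_1p_2p_3$ gives
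\[
u\sin(\pi/u)\,\Theta_g(n)=s_\xi(u/2)+\sum_{j=1}^3s_\xi\big(u(t_j-1/2)\big).
\]
We have $\sum_j\sin2\pi t_j=4\prod_j\sin\pi t_j$ and $(3\xi^2+\xi^3)/8<0.055$. So \eqref{eq:interp} gives $u\sin(\pi/u)|\Theta_g(n)|\ge\sigma(t)$. Furthermore,
\[
1.0076\,u^4\sin^2(\pi/u)\tan^2(\pi/u)<99.25\qquad(u\ge17.5).
\]

Let $f\ge0$ be smooth and supported in $(17.5,19.5)$. Split it into pieces of short support. To each piece apply Theorem~\ref{thm:sieve} in case (A1), with $u$ just below the support. This yields
\begin{equation}\label{eq:upper}
\Sigma:=\sum_{\substack{n=p_1p_2p_3\\ \mu(n)\ne0}}\frac{A(n)\sigma(t)^2f(v(n))}n\le99.3\int f(v)\frac{\d v}{v^3}+O(P\sup f)+o(1).
\end{equation}
Put
\[
\rho(v)=(6/5)^{39/4-1365/(8v)},
\]
so that $\rho(17.5)=1$ and $\rho(19.5)=6/5$. For a small $\eta>0$, choose $f(v)\le v^3\rho(v)$ with equality on $[17.5+\eta,19.5-\eta]$. The function $\rho$ is concave on $[17.5,19.5]$, and $\rho(18.5)<1.101$. Hence
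\begin{equation}\label{eq:219}
\Sigma\le219+O(P)+o(1).
\end{equation}

\subsubsection*{The lower bound}
Write $w=17.5-v_2-v_3$, and let $\mathcal D$ be the triangle $3\le v_2\le v_3\le w$. On $\mathcal D$ we have $35/6\le w\le11.5$. Define $T(v_2,v_3)$ by \eqref{eq:T}, with
\begin{gather*}
K_1=\tfrac12(\kappa(w)+\kappa(w+2)),\qquad K_1'=2.11,\\
K_j=\kappa(v_j),\qquad K_j'=\max\{2.11,\kappa(4v_j/3)\}\qquad(j=2,3).
\end{gather*}
Define also
\[
\Omega^*(v_2,v_3)=\min_{17.5\le v\le19.5}\rho(v)\,\Omega\Big(1-\frac{v_2+v_3}v,\frac{v_2}v,\frac{v_3}v\Big).
\]

Take a grid of squares of side $\eta$, and keep those in the interior of $\mathcal D$. To the square $I_2\times I_3$ with centre $(v_2,v_3)$, attach $I_1=[w+2\eta,w+2-2\eta]$. The pair $(K_1,K_1')$ is admissible for $I_1$, because $\kappa$ is convex and decreasing and $\kappa(70/9)+\kappa(94/9)<4.22$. The other two pairs are admissible for $I_2$ and $I_3$ after an increase by $O(\eta)$. For small $\eta$, Proposition~\ref{prop:quadratic} gives $|F_{I_1}(\psi)|\le0.68$. So Proposition~\ref{prop:triple} applies.

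If $v(p_j)\in I_j$ for each $j$, then $p_2<p_3<p_1$, and $n=p_1p_2p_3$ contributes
\[
A(n)\rho(v(n))\Omega(t)\prod_{j=1}^3\frac{v(p_j)}{p_j}
\]
to $\Sigma$. Different squares (taken half-open) give different $n$. Summing over the squares, we obtain
\begin{equation}\label{eq:lower}
\Sigma\ge2J-1+o(1),\qquad J=\iint_{\mathcal D}\Omega^*\,T_+\d v_2\d v_3,
\end{equation}
once $\eta$ is small enough. We shall check that $J>112$. Then \eqref{eq:219} and \eqref{eq:lower} give $P\gg1$, as required.

\subsubsection*{The integral}
Since $\kappa-2$ is log-convex, so are $R$ and $\beta$ as functions on $\mathcal D$. Hence $T$ is concave.

Where $\Omega$ is positive, we have
\[
\Omega(t)=16\prod_{j=1}^3\frac{\sin^2\pi t_j}{t_j}\cdot\Big(1-\frac{0.055}{4\prod_j\sin\pi t_j}\Big)^2,
\]
and each factor is log-concave. In the definition of $\Omega^*$, both $\log\rho(v)$ and the argument of $\Omega$ are affine in $1/v$. So the minimum is attained at $v=17.5$ or $v=19.5$. For fixed $v$ the argument is affine in $(v_2,v_3)$, so $\Omega^*$ is log-concave.

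By Jensen's inequality, if $\Omega^*T$ is positive at the vertices of a triangle, then its mean over the triangle is at least the geometric mean of the three vertex values. We use the following ten points. The values of $R$ and $\beta$ are rounded up, and those of $T$ and $\Omega^*$ are rounded down.
\[
\begin{array}{r|c|c|c|c|r}
&(v_2,v_3)&R&\beta&T&\Omega^*\\ \hline
1&(3,\,5.5)&1.620&0.815&0.048&90\\
2&(3,\,7.25)&1.592&0.805&0.062&116\\
3&(3.5,\,4)&1.509&0.759&0.113&69\\
4&(3.5,\,5.5)&1.423&0.727&0.157&111\\
5&(3.5,\,7)&1.402&0.719&0.168&134\\
6&(4,\,4)&1.430&0.728&0.154&85\\
7&(4.5,\,4.5)&1.350&0.699&0.194&119\\
8&(4.5,\,5.5)&1.313&0.685&0.213&151\\
9&(4.5,\,6.5)&1.301&0.680&0.220&160\\
10&(35/6,\,35/6)&1.273&0.680&0.227&174
\end{array}
\]
The ten triangles below lie in $\mathcal D$ and have disjoint interiors. For each we list the resulting lower bound for the integral of $\Omega^*T$.
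\[
\begin{array}{c|c|r||c|c|r}
\text{vertices}&\text{area}&\text{bound}&\text{vertices}&\text{area}&\text{bound}\\ \hline
1,2,5&7/16&3.8&4,7,8&1/2&11.7\\
1,4,5&3/8&4.4&4,5,8&3/4&17.4\\
1,3,4&3/8&3.1&5,8,9&1/2&14.7\\
3,4,6&3/8&4.5&7,8,10&2/3&20.5\\
4,6,7&1/2&8.6&8,9,10&2/3&23.6
\end{array}
\]
The bounds add up to $112.3$, so $J>112$. \qed

\subsection{Proof of Proposition~\ref{prop:quadratic}}
As in the work of Vinogradov and Linnik \cite{VL} on the least prime quadratic residue, we combine Burgess' bound with the positivity of $r=1*\psi$. Let $Z=q^{0.2501}$ and
\[
N(y)=\frac1{\log Z}\sum_{n\le Z^y}\frac{\Lambda(n)\psi(n)}n.
\]
All estimates below are uniform for bounded $y,y'\ge0$. The character $\psi$ is induced by $(d/\cdot)$ for some $|d|\le q$, and $\sum_{p\mid q}(\log p)/p=o(\log q)$. So Mertens' estimate and Lemma~\ref{le:inert} give
\begin{equation}\label{eq:N}
N(0)=0,\qquad|N(y)-N(y')|\le|y-y'|+o(1),\qquad N(y)\ge-2+o(1).
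\end{equation}
Put $y_0=w/0.7503\ge7.7$ and $\ell=2/0.7503<8/3$. It suffices to prove that
\begin{equation}\label{eq:goal}
|N(y_0+\ell)-N(y_0)|\le2-e^{-5/3}+o(1),
\end{equation}
because $(2-e^{-5/3})/\ell<0.6795$.

\subsubsection*{An integral equation}
The hyperbola method and Lemma~\ref{le:Burgess} give
\[
\sum_{n\le x}r(n)=bx+O(x^{1-\eta})\qquad(x\ge Z),
\]
with $b=b(\psi)\ge0$ and an absolute constant $\eta>0$. Set
\[
S=\sum_{m\le Z}\frac{r(m)}m\ge1,\qquad\lambda=\frac{b\log Z}{S}.
\]
Choose $m\le Z$ at random with probability $r(m)/(mS)$. Let $\tau=1-\log m/\log Z\in[0,1]$ and $\overline\tau=\E\tau$.

Divide the identity $r(n)\log n=\sum_{mk=n}r(m)\Lambda(k)(1+\psi(k))$ by $nS\log Z$, and sum over $n\le Z^{y+1}$. Partial summation for $n>Z$ on the left, and for $m>Z$ on the right, gives
\[
1-\overline\tau+\lambda\Big(y+\frac{y^2}2\Big)=y+\overline\tau+\E N(y+\tau)+\lambda\int_0^y(s+N(s))\d s+o(1+\lambda).
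\]
In other words, if
\[
Y(y)=\lambda-1-\lambda N(y),\qquad U(y)=1-2\overline\tau+\int_0^yY(s)\d s,
\]
then
\begin{equation}\label{eq:delay}
U(y)=\E N(y+\tau)+o(1+\lambda).
\end{equation}

By \eqref{eq:N} and \eqref{eq:delay}, the difference $U(1)-U(0)$ is at least $\lambda/2-1$ and at most $1$, up to $o(1+\lambda)$. Hence $\lambda\le4+o(1)$, and from now on all errors are $o(1)$. We omit them. In the same way,
\[
-3\le U(15)-U(0)\le15(3\lambda-1),
\]
so $\lambda\ge1/4$ for large $q$. The mean of $Y$ over any fixed interval lies in $[-1,1]$, and $Y$ is $\lambda$-Lipschitz. Therefore $|Y|\le1$. We also record that
\begin{equation}\label{eq:close}
|U(y)-N(y)|\le\overline\tau,\qquad|U(y)-N(y+1)|\le1-\overline\tau.
\end{equation}

\subsubsection*{A bound for $Y$ when $\lambda\le1$}
Let $V=\lambda-1-\lambda U$. Then $V'=-\lambda Y$ almost everywhere, and $|V-Y|\le\lambda\overline\tau$ by \eqref{eq:close}. In particular $|V(0)|\le1-\lambda+\lambda\overline\tau$. Integrating the inequality $|V'+\lambda V|\le\lambda^2\overline\tau$ gives
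\[
|V(y)|\le(1-\lambda)e^{-\lambda y}+\lambda\overline\tau.
\]
Also $|Y(y+1)-V(y)|\le\lambda(1-\overline\tau)$ by \eqref{eq:close}. Since $\lambda(y_0-1)\ge6.7/4>5/3$, we conclude that
\begin{equation}\label{eq:Y}
|Y(y_0)|\le\lambda+(1-\lambda)e^{-5/3}\qquad\text{if }\lambda\le1.
\end{equation}

\subsubsection*{Conclusion}
Fix a sign $\pm$, and put $X(s)=\pm(U(y_0+s)-N(y_0))-\overline\tau$. By \eqref{eq:close} we have $X(0)\le0$ and, almost everywhere,
\[
X'(s)=\pm Y(y_0)\mp\lambda\big(N(y_0+s)-N(y_0)\big)\le|Y(y_0)|-\lambda X(s).
\]
Integrate up to $s=\ell-1<5/3$ and use \eqref{eq:close} once more. This gives
\[
\pm\big(N(y_0+\ell)-N(y_0)\big)\le1+X(\ell-1)\le1+|Y(y_0)|\,\frac{1-e^{-5\lambda/3}}\lambda.
\]
The last fraction decreases with $\lambda$ and is at most $5/3$. If $\lambda\ge1$, then \eqref{eq:goal} follows from $|Y|\le1$. If $\lambda\le1$, then by \eqref{eq:Y} the right-hand side is at most
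\[
2-e^{-5\lambda/3}+\tfrac53(1-\lambda)e^{-5/3}\le2-e^{-5/3},
\]
where we used the convexity of the exponential function. This proves \eqref{eq:goal}. \qed

\end{document}
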